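\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}

\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathcal{V}}

\begin{document}

\title[Universal homology spheres]{Universal rational homology spheres, $g$-elements and large links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite simplicial complex of dimension $m$ is an induced subcomplex of a rational homology sphere of dimension $m+4$. In characteristic zero, therefore, Gorenstein* complexes have no forbidden subcomplexes of codimension four or more. It follows that the Lefschetz property can fail in every degree from four to the middle, in every dimension at least eight, and that no matrix of one-forms can take the place of a $g$-element. The van Kampen--Flores theorem and the Gr\"unbaum--Kalai--Sarkaria inequality fail for these spheres, and Chari's inequalities fail for level quotients of face rings.

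We also find the least size of links which forces an increasing $h$-vector, answering a question of Swartz.
\end{abstract}

\maketitle

The usual way to prove inequalities for an $h$-vector is to find a $g$-element, a one-form whose powers act injectively on an Artinian reduction of the face ring. Swartz proved that in characteristic zero every complex with a convex ear decomposition has one. He and Bj\"orner asked whether every doubly Cohen--Macaulay complex does \cite[Problem 4.2]{Sw}. Their question contains the algebraic $g$-conjecture for homology spheres. Nevo proved injectivity from degree one to degree two \cite{Ne}. In characteristic two the answer is yes, by the anisotropy method of Papadakis and Petrotou \cite{PP,APP,KX}, and Larson and Stapledon have drawn further consequences from this \cite{LS}. These theorems lift to characteristic zero for complexes which are doubly Cohen--Macaulay mod $2$, but not for the others.

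As Kalai observed, a sphere with a $g$-element cannot contain a dense subcomplex of the middle dimension or above \cite{Ka}. This is an algebraic form of the van Kampen--Flores theorem (see \cite{NW}). Our main result, Theorem \ref{main}, is that for rational homology spheres there is no such restriction at all. Every $m$-dimensional complex lies in one of dimension $m+4$, whereas a mod $2$ homology sphere may need dimension $2m+1$.

Section \ref{walls} reduces the theorem to the construction of a manifold with corners, and Section \ref{surgery} builds this manifold by rational surgery. The tools are due to Sullivan \cite{Su} and Wall \cite{Wa}. The closest earlier work we know is by Avramidi, who combined rational homotopy theory and rational surgery to construct manifold models of small dimension for duality groups \cite{Av}. Section \ref{rings} gives the consequences for face rings. They contradict the Lefschetz theorems stated in \cite{Ad,APP} to the extent that those include all rational homology spheres in characteristic zero. They do not affect characteristic two, or spheres which are homology spheres mod $2$. We do not decide whether the $h$-vectors of rational homology spheres themselves satisfy the $g$-theorem. The last section treats increasing $h$-vectors without $g$-elements.

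All complexes are finite. As in \cite{Sw}, $f_i$ counts faces of cardinality $i$, and the $h$-vector of a $(d-1)$-dimensional complex is given by $\sum h_it^i=\sum f_it^i(1-t)^{d-i}$. Homology has rational coefficients unless others are shown. A $(d-1)$-dimensional complex is a {\it homology sphere} if the link of every face $F$, including the empty face, has the homology of a sphere of dimension $d-1-|F|$. These are the Gorenstein* complexes over $\Q$, and they are doubly Cohen--Macaulay \cite{St}. We write $Fv$ for $F\cup\{v\}$.

\section{Walls}\label{walls}

Fix integers $n\ge s\ge 1$ and set $d=s+4$. Let $\Gamma$ be the complex of all subsets of $\{0,\dots,n\}$ of cardinality at most $s$. We will place $\Gamma$ in a $(d-1)$-dimensional homology sphere. Alexander duality dictates the homology of the complement of $\Gamma$ near each face, so we begin with these groups.

For $F\in\Gamma$ let $C_F$ be the complex of simplicial cochains supported on the faces containing $F$, graded by cardinality. Up to a shift this is the augmented cochain complex of $\lk F$, which is a full skeleton of a simplex. Hence it has cohomology only in cardinality $s$. Call this cohomology group $V_F$. It is spanned by the duals $G^*$ of the facets $G\supseteq F$.

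If $F\subseteq G$, then $C_G\subseteq C_F$, and this induces a map $V_G\to V_F$. The map is injective, since $C_F/C_{Fv}$ is the cochain complex of $(\lk F)-v$, which also has no cohomology below cardinality $s$. Let $\V_F$ be the chain complex with
$$(\V_F)_p=\bigoplus_{G\supseteq F,\ |G-F|=p}V_G,$$
whose differential is the alternating sum of these maps.

\begin{lem}\label{exact}
The homology of $\V_F$ is $\Q$ in degree $s-|F|$ and zero in all other degrees.
\end{lem}

\begin{proof}
Form the double complex $\bigoplus_{G\supseteq F}C_G$. It has one basis element for each pair $G\subseteq H$ of faces containing $F$, which we place in total degree $|G|-|H|$. For fixed $H$, the differential in $G$ gives the augmented chain complex of the simplex $H-F$. This is acyclic unless $H=F$. So the total homology is $\Q$ in degree zero. Taking cohomology in $H$ first gives $\V_F$, with $V_G$ in total degree $|G|-s$.
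\end{proof}

\begin{defn}
A {\bf wall system} is a family of compact smooth manifolds with corners $X_F$, $F\in\Gamma$, with the following properties.
\begin{enumerate}
\item $\dim X_F=d-1-|F|$ and $\partial X_F=\bigcup_{v\notin F} X_{Fv}$.
\item $X_F\cap X_G=X_{F\cup G}$, where $X_H$ is empty if $H\notin\Gamma$.
\item Along the interior of $X_G$, the $X_F$ with $F\subseteq G$ meet like the faces of the orthant $[0,\infty)^G$.
\end{enumerate}
The system is {\bf exact} if $\tilde H_i(X_F)=0$ for $i\ne3$ and there are isomorphisms $H_3(X_F)\cong V_F$ which commute with the inclusions.
\end{defn}

\begin{prop}\label{glue}
If there is an exact wall system, then $\Gamma$ is an induced subcomplex of a $(d-1)$-dimensional homology sphere.
\end{prop}

\begin{proof}
Triangulate $X_\emptyset$, using new vertices, so that every $X_F$ is a subcomplex. Let $\Sigma$ consist of all $F\cup\tau$, where $F\in\Gamma$ and $\tau$ is a possibly empty face of $X_F$. This is a pure $(d-1)$-dimensional complex, and $\Gamma$ is an induced subcomplex of it.

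Filter the augmented chain complex of $\lk_\Sigma(F\cup\tau)$ by the number of vertices from $\Gamma$. The resulting spectral sequence converges to the reduced homology of this link, and
$$E^1_{p,q}=\bigoplus_G\tilde H_q(\lk_{X_G}\tau),$$
where $G\supseteq F$, $|G-F|=p$ and $\tau\in X_G$.

Suppose $\tau\ne\emptyset$, and let $H$ be the largest face with $\tau\in X_H$. Then $\tau$ is an interior face of $X_H$ and a boundary face of $X_G$ for every $G\subsetneq H$. So only $G=H$ contributes. It gives one copy of $\Q$, in total degree
$$|H-F|+(d-1-|H|-|\tau|)=d-1-|F|-|\tau|.$$

Now suppose $\tau=\emptyset$. The only nonzero row is $q=3$, and it is $\V_F$. By Lemma \ref{exact} it gives one copy of $\Q$, in total degree $3+s-|F|=d-1-|F|$.
\end{proof}

\section{Rational surgery}\label{surgery}

The walls will be built from the facets of $\Gamma$ downward. To keep the choices at different faces compatible, we map every wall to a model chosen in advance. Over $\Q$ there is a canonical one.

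\begin{lem}\label{models}
There are $2$-connected CW complexes $Y_F$, $F\in\Gamma$, such that $Y_G$ is a subcomplex of $Y_F$ whenever $F\subseteq G$, and $\tilde H_*(Y_F;\Z)$ is $V_F$, concentrated in degree three. The inclusions induce the given maps $V_G\to V_F$.
\end{lem}

\begin{proof}
Let $V$ be a finite-dimensional rational vector space. Take the free graded Lie algebra generated by $V$ in degree two. Its cochain algebra is a simply connected minimal Sullivan algebra of finite type, with cohomology $\Q$ in degree zero and $V^*$ in degree three. Let $Y(V)$ be its spatial realization. By \cite[\S\S17, 23]{FHT}, $Y(V)$ is a simply connected rational space with the same cohomology. So it is $2$-connected, and its reduced integral homology is $V$ in degree three.

Each step of this construction is a functor, not just a functor up to homotopy. An injective linear map has a left inverse, so it induces an injection of simplicial sets, and hence the inclusion of a subcomplex. Let $Y_F$ be the image of $Y(V_F)$ in $Y(V_\emptyset)$.
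\end{proof}

Given a map $B\to Y$, we use $(Y,B)$ for its mapping cylinder pair. It is a {\it Poincar\'e pair} of dimension $r$, with fundamental class $[Y]\in H_r(Y,B)$, if its homology is finite-dimensional, cap product with $[Y]$ gives isomorphisms $H^i(Y)\to H_{r-i}(Y,B)$, and $\partial[Y]$ gives Poincar\'e duality for $B$. A {\it framing} is a trivialization of the stable tangent bundle.

The next lemma is the simply connected, rational case of Wall's $\pi$-$\pi$ theorem \cite[Chapter 4]{Wa}. We include a proof because our targets are not finite complexes.

\begin{lem}\label{pipi}
Let $Y'\subseteq Y$ be simply connected CW complexes. Let $X$ be a compact framed manifold of dimension $r\ge5$ whose boundary is the union of two manifolds $M$ and $Z$ along their common nonempty boundary. Let $f:(X,Z)\to(Y,Y')$ be a map, and let $B$ be the union of $M$ and the mapping cylinder of $\partial M\to Y'$. Assume that $(Y',\partial Z)$ and $(Y,B)$ are Poincar\'e pairs with fundamental classes $f_*[Z]$ and $f_*[X]$. If $r=5$, assume also that $Z\to Y'$ is a homology isomorphism.

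Then $X$, $Z$ and $f$ can be changed, keeping $M$ with its framing and its map, so that $X\to Y$ and $Z\to Y'$ are homology isomorphisms. If $r=5$, then $Z$ need not be changed.
\end{lem}

\begin{proof}
The maps have degree one, so they are onto in homology. Write $K_i(X)$, $K_i(Z)$ and $K_i(X,Z)$ for the kernels. These groups form a long exact sequence. As $M$ is common to the source and the target, intersection numbers give perfect pairings
$$K_i(X)\times K_{r-i}(X,Z)\to\Q,\qquad K_i(Z)\times K_{r-1-i}(Z)\to\Q$$
\cite[Lemma 2.2]{Wa}. All of the modifications below are framed bordisms relative to $M$, so these facts persist. A surgery on $Z$ is performed by attaching a handle to $X$.

{\it Below the middle dimension.} If $r\ge6$, use surgeries on spheres of dimension zero and one to make $Z$ connected and simply connected. The rational relative Hurewicz theorem then identifies the first nonzero $K_i(Z)$ with $\pi_{i+1}(Y',Z)\otimes\Q$. When $2i+1<\dim Z$, a basis is represented by disjoint embedded spheres, and framed surgery on them kills $K_i(Z)$ \cite[Chapter 1]{Wa}. Next do the same in the interior of $X$, for every $r\ge5$. Now $X$ is simply connected, $K_i(X)=0$ for $2i+1<r$, and $K_i(Z)=0$ for $2i+1<r-1$.

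{\it The case $r=2p$.} Here $p\ge3$. The group $K_i(X,Z)$ vanishes for $i<p$ by the exact sequence, and for $i>p$ by duality. There is an exact sequence
$$K_p(X)\to K_p(X,Z)\to K_{p-1}(Z)\to0.$$
Its outer terms are $\pi_{p+1}(Y,X)\otimes\Q$ and $\pi_p(Y',Z)\otimes\Q$, and $\pi_p(Y,X)\otimes\Q=0$. After taking multiples, we therefore get a basis of $K_p(X,Z)$ represented by maps $(D^p,S^{p-1})\to(X,Z)$ which become null-homotopic in $(Y,Y')$.

In general position these discs have only isolated interior double points. Since $\pi_1(X,Z)$ is trivial and $p\ge3$, the double points can be pushed off across $Z$ \cite[Chapter 4]{Wa}. So assume that the discs are embedded and disjoint. Deform $f$ so that it sends their tubular neighborhoods into $Y'$, and remove these neighborhoods from $X$. By excision, the new pair has $K_*(X,Z)=0$. Duality gives $K_*(X)=0$, and then $K_*(Z)=0$.

{\it The case $r=2p+1$.} We first make $K_*(Z)$ zero. If $p=2$, this is the hypothesis. Otherwise only $K_p(Z)$ remains. Let $L$ be the kernel of $K_p(Z)\to K_p(X)$. This map is adjoint to the boundary map $K_{p+1}(X,Z)\to K_p(Z)$, whose image is $L$. Hence $L=L^\perp$.

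Represent a basis of $L$ by elements of $\pi_{p+1}(Y',Z)$, and so by framed immersed spheres. Their intersection numbers vanish. Their self-intersection invariants vanish if $p$ is even, and vanish after doubling each element if $p$ is odd. Since $Z$ is simply connected and $2p\ge6$, the Whitney trick makes the spheres embedded and disjoint \cite[Theorem 5.2]{Wa}. Surgery on them replaces $K_p(Z)$ by $L^\perp/L=0$. The spheres are linearly independent, so their meridians are null-homologous in their complement, and no lower homology is created.

Repeat the surgeries below the middle dimension in $X$. Now $K_p(X)$ is dual to $K_{p+1}(X)$, and the other kernels are zero. If $K_p(X)\ne0$, general position represents a nonzero class by an embedded sphere on which framed surgery is possible. Some class in $K_{p+1}(X)$ has nonzero intersection number with this sphere, so its meridian is null-homologous in its complement. The surgery therefore lowers the dimension of $K_p(X)$ by one, and it preserves simple connectivity and the lower homology. After finitely many steps $K_*(X)=0$.
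\end{proof}

We return to $\Gamma$. Call a wall $X_F$ {\it good} if it comes with a framing and a homology isomorphism $f_F:X_F\to Y_F$, both of which restrict to those of $X_G$ for all $G\supseteq F$. To make sense of restriction, we regard the framing as a stable trivialization of $TX_F\oplus\R^F$. Along $X_G$ the inward normals identify this bundle with $TX_G\oplus\R^G$.

With this convention the pieces $X_G\times[0,1)^{G-F}$, for $G\supsetneq F$, fit together to form a framed collar of $\bigcup_{G\supsetneq F}X_G$. So we may round the corners of this union, fill it in with a framed manifold, and glue the collar back on to restore the corners. We do this without further comment.

\begin{lem}\label{dual}
Let $r=d-1-|F|\ge5$. Suppose that good walls $X_G$ have been built for all $G\supsetneq F$, with the possible exception of $G=F0$. Let $B$ be their union, with the mapping cylinder of $\bigcup_{G\supsetneq F0}X_G\to Y_{F0}$ in place of $X_{F0}$ if that wall is missing. If $B$ satisfies Poincar\'e duality with fundamental class $[B]\in H_{r-1}(B)$, then $[B]$ lifts uniquely to a class $[Y]\in H_r(Y_F,B)$, and this makes $(Y_F,B)$ a Poincar\'e pair.
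\end{lem}

\begin{proof}
The lift exists and is unique because $H_r(Y_F)=H_{r-1}(Y_F)=0$. The Mayer--Vietoris spectral sequence for $H_*(Y_F,B)$ has
$$E^1_{p,q}=\bigoplus_{G\supseteq F,\ |G-F|=p}H_q(Y_G).$$
The row $q=0$ is the augmented chain complex of $\lk F$. Its homology is $V_F^*$, at $p=s-|F|=r-3$. The row $q=3$ is $\V_F$, whose homology is $\Q$, at the same value of $p$. Thus $H_r(Y_F,B)\cong\Q$ and $H_{r-3}(Y_F,B)\cong V_F^*$, and the other groups are zero.

It remains to see that cap product with $[Y]$ is injective on $H^3(Y_F)$. The walls of the facets containing $F$ lie in $B$, and their classes span $V_F$. So a nonzero $\phi\in H^3(Y_F)$ has nonzero restriction to $B$. Hence $\partial(\phi\cap[Y])=\pm\,\phi|_B\cap[B]\ne0$.
\end{proof}

\begin{thm}\label{main}
Every finite simplicial complex of dimension $m$ is an induced subcomplex of a homology sphere of dimension $m+4$.
\end{thm}

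\begin{proof}
Set $s=m+1$ and choose $n$ so that the given complex lies in $\Gamma$. It is enough to prove the theorem for $\Gamma$. Indeed, we can then stellarly subdivide the unwanted faces of $\Gamma$, in order of decreasing dimension. By Proposition \ref{glue} it is enough to build good walls for all faces.

If $|G|=s$, let $X_G=S^3$, with a framing which extends over $D^4$. The framing and the order of the vertices orient $X_G$. Let $f_G$ represent $G^*\in V_G=\pi_3(Y_G)$.

If $|F|=s-1$, let $X_F$ be the framed connected sum of four-discs bounded by the spheres $X_{Fv}$. It is a four-sphere with holes. In its oriented boundary the $X_{Fv}$ occur with the signs of the simplicial coboundary of $F^*$, up to a common sign. So their sum is zero in $\pi_3(Y_F)=V_F$, and the maps $f_{Fv}$ extend over $X_F$. This sum is the only relation in $H_3(X_F)$, and the coboundary of $F^*$ is the only relation in $V_F$. Thus $X_F$ is good.

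The remaining walls are built in pairs. We take the faces $F$ with $0\notin F$ and $|F|\le s-2$ in order of decreasing cardinality, and construct $X_F$ together with $X_{F0}$. When $F$ is reached, every other $X_G$ with $G\supsetneq F$ is already good. Let $r=d-1-|F|$ and
$$M=\bigcup_{v\notin F0}X_{Fv},\qquad\text{so that}\qquad\partial M=\bigcup_{v\notin F0}X_{Fv0}.$$
Then $M$ is a framed $(r-1)$-manifold with a map $(M,\partial M)\to(Y_F,Y_{F0})$.

We claim that this map bounds: there is a framed $X$ with $\partial X=M\cup Z$ and an extension $f:(X,Z)\to(Y_F,Y_{F0})$. The framed bordism groups of a point are finite in positive dimensions. So for a pair whose integral homology groups are rational vector spaces, framed bordism agrees with homology, by the Atiyah--Hirzebruch spectral sequence. If $r\ge6$, the relevant group is therefore $H_{r-1}(Y_F,Y_{F0})=0$. If $r=5$, then $X_{F0}$ has already been built, and we take $Z=X_{F0}$. The closed four-manifold $M\cup Z$ bounds over $Y_F$, since the fourth stable stem and $H_4(Y_F)$ are both zero. This proves the claim.

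The pair $(Y_{F0},\partial M)$ is a Poincar\'e pair. This follows from Lemma \ref{dual} applied to $F0$ when $r\ge6$, and from the goodness of $X_{F0}$ when $r=5$. Gluing it to $M$ gives a space $B$ which satisfies Poincar\'e duality. By Lemma \ref{dual} again, $(Y_F,B)$ is a Poincar\'e pair. Uniqueness of the lifts shows that the fundamental classes are $f_*[Z]$ and $f_*[X]$. Now apply Lemma \ref{pipi}, and take the resulting $X$ and $Z$ for $X_F$ and $X_{F0}$.

The induction ends with $F=\emptyset$. Good walls form an exact wall system.
\end{proof}

Larger codimensions follow by suspension. Codimension one is impossible: if a homology sphere contains the join of $K_5$ and a simplex in codimension one, then the link of that simplex is a two-sphere containing $K_5$.

\begin{prob}
Does Theorem \ref{main} hold in codimension two or three?
\end{prob}

One consequence needs no algebra. The Gr\"unbaum--Kalai--Sarkaria inequality says that an $m$-dimensional subcomplex of a $2m$-sphere has $f_{m+1}\le(m+2)f_m$ (see \cite{Ad,Ka}).

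\begin{cor}
For every $m\ge4$ there are homology spheres of dimension $2m$ which contain the $m$-skeleton of an arbitrarily large simplex. In particular, neither the van Kampen--Flores theorem nor any inequality $f_{m+1}\le Cf_m$ for subcomplexes holds for rational homology spheres.
\end{cor}

\section{Face rings}\label{rings}

Let $d\ge9$ and $n>d$. In this section $\Sigma$ is a $(d-1)$-dimensional homology sphere containing the complex $\Gamma$ of Section \ref{walls}, with $s=d-4$. The field $k$ has characteristic zero. Since $\Sigma$ has finitely many links, all but finitely many positive characteristics would do as well.

For a linear system of parameters (l.s.o.p.) $\Theta$, write $k(\Sigma)=k[\Sigma]/\Theta$. This algebra satisfies Poincar\'e duality, with top degree $d$, and its Hilbert function is the $h$-vector \cite{St}. A {\it $g$-element} is a one-form $\omega$ such that $\omega^{d-2j}:k(\Sigma)_j\to k(\Sigma)_{d-j}$ is injective for all $j\le d/2$.

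\begin{thm}\label{fail}
Let $\Theta$ be any l.s.o.p.\ for $k[\Sigma]$ and let $4\le j<d$.
\begin{enumerate}
\item[a.] For every one-form $\omega$, the kernel of $\omega:k(\Sigma)_j\to k(\Sigma)_{j+1}$ has dimension at least $\binom{n-j-1}{d-j}$.
\item[b.] If a matrix of one-forms defines an injection $k(\Sigma)_j^{\oplus a}\to k(\Sigma)_{j+1}^{\oplus a'}$, then $a'\ge\frac{n-j}{d-j}\,a$.
\end{enumerate}
In particular $\Sigma$ has no $g$-element, and the required injectivity fails for every $j$ with $4\le j<d/2$.
\end{thm}

\begin{proof}
Through degree $d-4$, the ring $k[\Gamma]$ agrees with a polynomial ring in $n+1$ variables. So in these degrees $k[\Gamma]/\Theta$ agrees with a polynomial ring in $b\ge n+1-d$ variables. Let $I$ be the kernel of $k(\Sigma)\to k[\Gamma]/\Theta$ and let $W$ be its annihilator. By duality, for $4\le j\le d$,
$$\dim W_j=\dim(k[\Gamma]/\Theta)_{d-j}=\binom{b+d-j-1}{d-j}.$$
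Every one-form maps $W_j$ into $W_{j+1}$. Both assertions follow, since
$$\dim W_j-\dim W_{j+1}=\binom{b+d-j-2}{d-j},\qquad
\frac{\dim W_j}{\dim W_{j+1}}=\frac{b+d-j-1}{d-j}.\qedhere$$
\end{proof}

As $n$ is arbitrary, part (b) rules out using matrices in place of a single one-form, even to compare $h_j$ and $h_{j+1}$ up to a constant factor. By \cite{PP}, $\Sigma$ is not a homology sphere mod $2$. Some of its links have $2$-torsion in their homology.

The failure can also be seen in face numbers. The {\it level quotient} of $k(\Delta)$ is obtained by dividing out, in each degree $i$, the elements annihilated by $k(\Delta)_{d-i}$. Let $\bar h_i$ be its Hilbert function for generic $\Theta$. If $\Delta$ is doubly Cohen--Macaulay, then $\bar h_i=h_i$. In characteristic two, Chari's inequalities $\bar h_i\le\bar h_{d-i}$, $i\le d/2$, hold for every complex with nonzero top homology \cite{APP,LS}.

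\begin{thm}\label{level}
Let $\Delta$ be the union of two copies of $\Sigma$ along $\Gamma$. Then $\bar h_i=h_i(\Delta)$ for $i\le d-4$, and
$$\bar h_i>\bar h_{d-i}\qquad\text{for all }4\le i<d/2.$$
\end{thm}

\begin{proof}
There is an exact sequence
$$0\to k[\Delta]\to k[\Sigma]\oplus k[\Sigma]\to k[\Gamma]\to0.$$
Let $i\le d-4$. A generic $\Theta$ restricts to $d$ independent forms in the variables of $\Gamma$, so its first Koszul homology on $k[\Gamma]$ is zero in degree $i$. The sequence therefore stays exact in degree $i$ after dividing by $\Theta$.

Hence a nonzero element of $k(\Delta)_i$ restricts to a nonzero element on one of the two spheres. By duality on that sphere, it is not annihilated by $k(\Delta)_{d-i}$. So
$$\bar h_i=\dim k(\Delta)_i=2h_i(\Sigma)-\binom{n-d+i}{i}.$$
Comparing Hilbert series in the exact sequence gives the same value for $h_i(\Delta)$. Finally, $h_i(\Sigma)=h_{d-i}(\Sigma)$, while the binomial coefficient strictly increases with $i$.
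\end{proof}

The complex $\Delta$ is not Cohen--Macaulay, since the facets of $\Gamma$ have disconnected links in it. So the numerical half of the question of Bj\"orner and Swartz is still open.

\begin{prob}
Is there a doubly Cohen--Macaulay complex over $\Q$ with $h_i>h_{i+1}$ for some $i<d/2$?
\end{prob}

\section{Large links}\label{links}

Swartz gave a second source of increasing $h$-vectors, which needs no $g$-element. Let $q(i,d)$ be the least $q$ with the following property: if $\Delta$ is a pure $(d-1)$-dimensional complex in which the link of every face of cardinality $i-1$ has at least $q$ vertices, then $h_0<\dots<h_i$. He bounded $q(i,d)$ by a polynomial of degree $i-1$ in $d$ and asked for its value \cite[Problem 4.12]{Sw}. For fixed $i$ it is linear in $d$.

\begin{thm}
For $2\le i\le d$,
$$q(i,d)=\max_{2\le j\le i}\,j(d+3-j)-i.$$
In particular $q(i,d)=i(d+2-i)$ when $i\le(d+3)/2$.
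\end{thm}

\begin{proof}
Let $q$ be the right-hand side, and suppose that the links have at least $q$ vertices. By purity, for $j\le i$ the link of a face of cardinality $j-1$ has at least $q+i-j$ vertices. Double counting gives $f_j\ge(d+2-j)f_{j-1}$ for $2\le j\le i$. Also $f_1>d+1$, so $h_0<h_1$. Now
$$h_j-h_{j-1}=\sum_{a=0}^j(-1)^aT_a,\qquad T_a=\binom{d+1-j+a}{a}f_{j-a},$$
and the inequalities above give $T_a\ge(a+1)T_{a+1}$. For $j\ge2$ we have $T_2>0$, so the sum is positive.

For the converse, let $j$ attain the maximum and set $N=j(d+3-j)-2$. Then $N\ge d$. Let $P\ge N$ be a prime. Inside $\{1,\dots,N\}\times\mathbb F_P$, take the graphs of all polynomials over $\mathbb F_P$ of degree at most $j-2$. Let the facets of $\Delta$ be the $d$-subsets of these graphs. The link of a face of cardinality $i-1$ has at least $N-i+1=q-1$ vertices.

Two graphs share at most $j-2$ points. So $f_j=\binom NjP^{j-1}$ and $f_{j-1}=\binom N{j-1}P^{j-1}$, while the earlier face numbers are $O(P^{j-2})$. As $f_j/f_{j-1}=d+2-j-1/j$, we get $h_j<h_{j-1}$ for large $P$.
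\end{proof}

\end{document}
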